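\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\calx}{\mathcal X}
\newcommand{\calo}{\mathcal O}
\newcommand{\cale}{\mathcal E}
\newcommand{\calw}{\mathcal W}
\newcommand{\calk}{\mathcal K}
\newcommand{\cali}{\mathcal I}
\newcommand{\calj}{\mathcal J}
\newcommand{\m}{\mathfrak m}
\newcommand{\Fq}{\mathbf F_q}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}

\title{The system $u$-invariants of the function fields of $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a field $K$, let $u_r(K)$ be the largest number of variables in which
$r$ quadratic forms over $K$ can fail to have a common non-trivial zero.
For the function field of a $p$-adic curve it is known that $u_1=8$ and
$u_2=16$. We prove that $u_r=8r$ for every $r$, once $p$ exceeds a bound
which depends only on $r$.
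\end{abstract}

\section*{Introduction}

Let $K$ be the function field of a $p$-adic curve. Do any $r$ quadratic
forms in $8r+1$ variables over $K$ have a common non-trivial zero? Write
$u_r(K)$ for the supremum of the number of variables in a system of $r$
quadratic forms with only the trivial zero. The question is then whether
$u_r(K)=8r$. We show that this holds for all large $p$, uniformly in the
$p$-adic field, the curve and the forms.

Parimala and Suresh ([PS], 4.6) settled the case $r=1$, $p\neq2$, and
Harbater, Hartmann and Krashen ([HHK]) gave a proof by patching. Leep
([L2]), using a theorem of Heath-Brown ([HB1]), computed $u_1$ for all $p$
and all transcendence degrees. His result also gives $u_2(K)=16$ (cf.\
[HB2], Theorem 7). This method finds a zero over an extension of odd degree
and descends it by the theorems of Springer and Amer--Brumer, which are not
available for three or more forms. For $r\geq3$ the published bounds known
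to us are quadratic in $r$; for instance $u_r(K)\leq4r(r+1)$ by [L1]. The
theorem of Ax and Kochen ([AK]) handles $8r+1$ variables over
$\mathbf Q_p(t)$, but only when $p$ is large in terms of the degrees in $t$
of the coefficients (cf.\ [Z]). So it does not determine
$u_r(\mathbf Q_p(t))$ for any $p$. We prove the following:

\paragraph*{Theorem.} For every $r\geq1$ there is a number $p_0(r)$ with
the following property. Let $p>p_0(r)$ and let $K$ be either
\begin{enumerate}
\item[(a)] the function field of a curve over a non-archimedean local field
of residue characteristic $p$, or
\item[(b)] the field of fractions of a complete Noetherian local domain of
dimension two with finite residue field of characteristic $p$.
\end{enumerate}
Then $u_r(K)=8r$.

\medskip

No smoothness is assumed of the forms. We do not compute $p_0(r)$, and we
have not been able to remove the condition on $p$; for $p$-adic curves and
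$r\leq2$ the results above do not need it. Since $u_r(k(t))\geq2u_r(k)$,
removing it would prove Artin's conjecture $u_r(k)=4r$ for every $p$-adic
field $k$. That conjecture is known when the residue field has at least
$(2r)^r$ elements ([HB1]) and is open in general.

The proof takes place on a regular model of $K$ and has three steps.
\begin{enumerate}
\item At each point of codimension one we choose a minimal model of the
system, in the manner of [BLM] and [HB1]. Kempf's theorem ([K]) bounds the
order of its invariants. (Kempf's theorem is also used to obtain minimal
models, for systems of cubic forms, by Dietmann and Wooley ([DW]).)
\item At a closed point we minimize again, among submodules of finite
colength, in the spirit of Langton ([La]). The result is not free, but its
number of generators is bounded in terms of $r$. This is the source of the
uniformity.
\item On each component of the special fibre the circle method gives a zero
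which agrees with the local zeros and has no obstruction to lifting. The
exponential sums are those of [HB1]. We need a count of forms of given rank
which remains useful when the size of the system tends to infinity over a
fixed finite field.
\end{enumerate}

\section*{1. Some Preliminaries}

All rings are Noetherian and contain $\frac12$, and $\ell$ denotes length.
We fix $r\geq1$ and put
$$n=8r+1,\qquad \theta=\frac n{2r}=4+\frac1{2r},\qquad \tau=2+\frac1{8r}.$$
Thus $2<\tau<\theta/2$. We call a prime {\it large} if it exceeds a
suitable bound depending only on $r$.

A {\it system} $(E,W)$ over a ring $A$ is a symmetric bilinear map
$B:E\times E\to W$ of finitely generated $A$-modules. We write
$Q(x)=B(x,x)$. A {\it regular zero} is an $x\in E$ with $Q(x)=0$ and
$B(x,E)=W$. A {\it subsystem} is a pair of submodules $E'\subset E$,
$W'\subset W$ of finite colength with $B(E',E')\subset W'$. The system is
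{\it $\sigma$-minimal} if
$$\sigma\,\ell(W/W')\leq\ell(E/E')$$
for every subsystem. Over a local ring $(A,\m)$, the reduction
$(E/\m E,W/\m W)$ of a $\sigma$-minimal system is $\sigma$-minimal.

\paragraph*{Lemma 1.1} Over a complete local ring, a regular zero of the
reduction of a system lifts to a regular zero of the system.

\paragraph*{Proof.} Every lift $x$ satisfies $B(x,E)=W$ by Nakayama's
lemma. If $Q(x)\in\m^iW$, choose $y\in\m^iE$ with $2B(x,y)=-Q(x)$. Then
$Q(x+y)\in\m^{2i}W$, and the iteration converges. \hfill$\Box$

\medskip

Minimality need not survive an unramified extension. The following weaker
property does.

\paragraph*{Lemma 1.2} Let $(E,W)$ be a $\sigma$-minimal system over a
discrete valuation ring $A$. Let $A'$ be a discrete valuation ring which is
a localization of an \'etale $A$-algebra. Let $(E_a)_{a\geq0}$ and
$(W_b)_{b\geq0}$ be increasing sequences of submodules of finite colength
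in $E_{A'}$ and $W_{A'}$, eventually equal to $E_{A'}$ and $W_{A'}$, with
$B(E_a,E_{a'})\subset W_{a+a'}$. Then
$$\sigma\sum_b\ell(W_{A'}/W_b)\leq2\sum_a\ell(E_{A'}/E_a).$$

\paragraph*{Proof.} Let $\pi$ be a parameter of $A$ and let $\pi^M$ kill all
these quotients. We have $A'/\pi^M=(A/\pi^M)[T]/(f)$, with $f$ monic, and
irreducible and separable modulo $\pi$. The $f$-adic completion of
$(A/\pi^M)[T]$ is $(A'/\pi^M)[[f]]$. Let $E^\sharp\subset E[T]$ and
$W^\sharp\subset W[T]$ be the inverse images of $\prod E_af^a$ and
$\prod W_bf^b$. These are $A[T]$-submodules with
$B(E^\sharp,E^\sharp)\subset W^\sharp$. Their colengths over $A$ are
$\deg f$ times the two sums in the statement.

Let $E^\sharp_a\subset E$ consist of the coefficients of $T^a$ in the
elements of $E^\sharp$ of degree at most $a$, and define $W^\sharp_b$
likewise. The two colengths equal $\sum\ell(E/E^\sharp_a)$ and
$\sum\ell(W/W^\sharp_b)$. Since
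$B(E^\sharp_a,E^\sharp_a)\subset W^\sharp_{2a}\subset W^\sharp_{2a+1}$, the
inequality follows from minimality. \hfill$\Box$

\medskip

Suppose that $E$ and $W$ have bases $e_1,\dots,e_n$ and $f_1,\dots,f_r$,
and write $B(e_i,e_j)=\sum_l B_{ij}^lf_l$. The group $SL_n\times SL_r$ acts
on the coefficients $B_{ij}^l$. Fix finitely many invariant forms
$\Delta_\alpha$ with integer coefficients which define the null cone in
characteristic zero. We may take them of one degree $d$, divisible by $nr$.
Changing the bases by $g\in GL_n$ and $h\in GL_r$ multiplies each
$\Delta_\alpha$ by
\begin{equation}
\det(g)^{2d/n}\det(h)^{-d/r}.
\end{equation}
A system of dimensions $n,r$ over a field is {\it semistable} if some
$\Delta_\alpha$ does not vanish on it.

\paragraph*{Lemma 1.3} Let $m\geq1$. Let $F$ be a field whose
characteristic is zero or exceeds a suitable bound in $r$ and $m$. Let
$(V,W)$ be a system of dimensions $n,r$ over $F$, with gradings by
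$\mathbf Z/m\mathbf Z$ which $B$ respects. If it is not semistable, there
are homogeneous bases and integers $a_i,b_l$ such that
$\sum a_i=\sum b_l=0$ and
\begin{equation}
B_{ij}^l\neq0\ \Longrightarrow\ a_i+a_j>b_l.
\end{equation}

\paragraph*{Proof.} Suppose that $F$ has characteristic zero. We measure
one-parameter subgroups by $\sum a_i^2+\sum b_l^2$. Kempf ([K], \S3) shows
that the optimal destabilizing one-parameter subgroups of an unstable
vector define a single parabolic subgroup and are conjugate under it. They
therefore determine unique weighted flags in $V_{\bar F}$ and
$W_{\bar F}$, and (2) holds in all bases adapted to these flags. By
uniqueness the flags are stable under the Galois group and under $\mu_m$.
So they are graded and defined over $F$, and we may choose homogeneous
adapted bases.

Whether suitable weights exist depends only on which of the $B_{ij}^l$
vanish. So the assertion is a first order sentence about $F$. As it holds
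in all fields of characteristic zero, it holds in all fields of
sufficiently high characteristic. \hfill$\Box$

\paragraph*{Corollary 1.4} Over a field of zero or large characteristic, an
$(n/r)$-minimal system of dimensions $n,r$ is semistable.

\paragraph*{Proof.} Otherwise apply (1.3) with $m=1$. For real $\gamma$,
the $e_i$ with $a_i\leq\gamma$ and the $f_l$ with $b_l+1\leq2\gamma$ span a
subsystem. Hence
$$\frac nr\,\#\{l:(b_l+1)/2>\gamma\}\leq\#\{i:a_i>\gamma\}.$$
Integrating over $\gamma\geq-M$, with $M$ sufficiently big, gives
$n/2+nM\leq nM$, which is absurd. \hfill$\Box$

\medskip

For a system of free modules of ranks $n,r$ over a discrete valuation ring
with valuation $v$, put $\delta(E,W)=\min_\alpha v(\Delta_\alpha)\geq0$. By
(1), every subsystem satisfies
\begin{equation}
0\leq\delta(E',W')=\delta(E,W)+\frac{2d}n\bigl(\ell(E/E')-\theta\,\ell(W/W')\bigr).
\end{equation}

\paragraph*{Proposition 1.5} Let $A$ be a discrete valuation ring whose
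residue characteristic is zero or large. A semistable system over its field
of fractions contains a $\theta$-minimal system of $A$-lattices $(E,W)$
with $\delta(E,W)\leq3d$.

\paragraph*{Proof.} By (3), a system of lattices with least $\delta$ is
$\theta$-minimal. So it suffices to find one with $\delta\leq3d$.

Consider bases, together with rational weights $a_i,b_l$, such that
\begin{equation}
v(B_{ij}^l)+a_i+a_j-b_l\geq0\quad\mbox{for all }i,j,l,
\end{equation}
and put
$$h=\min_\alpha v(\Delta_\alpha)+\frac{2d}n\sum a_i-\frac dr\sum b_l .$$
Let $\pi$ be a parameter. By (1), $h$ is the least valuation of the
invariants in the bases $\pi^{a_i}e_i$, $\pi^{b_l}f_l$, so $h\geq0$. For
fixed bases, minimizing $h$ is a linear programme with integral constants,
whose matrix belongs to a finite list depending only on $r$. By Cramer's
rule it has a solution with weights in $\frac1m\mathbf Z$, where $m$
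depends only on $r$. Hence $h$ attains a minimum over all bases and
weights, at weights in $\frac1m\mathbf Z$. Multiplying the basis vectors by
powers of $\pi$, we arrange that $a_i,b_l\in[0,1)$.

Suppose that $h>0$. The residues of the elements
$\pi^{a_i+a_j-b_l}B_{ij}^l$ define a system over the residue field of $A$.
It is graded by $\frac1m\mathbf Z/\mathbf Z$ and is not semistable. Take
homogeneous bases and integers $a_i',b_l'$ as in (1.3). The change of bases
mixes only vectors of equal weight, so it lifts to a change of bases over
$A$ which preserves (4) and $h$. For small rational $\epsilon>0$ the
weights $a_i+\epsilon a_i'$, $b_l+\epsilon b_l'$ now satisfy (4) strictly,
with the same $h$. A slight increase of $b_1$ lowers $h$, a contradiction.

Thus $h=0$. Replace all $a_i$ by $1$ and all $b_l$ by $0$. Then (4) still
holds and $h\leq3d$. So the $\pi e_i$ and the $f_l$ span the required
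lattices. \hfill$\Box$

\section*{2. Systems over Finite Fields}

In this section $(V,W)$ is a system over $\Fq$, with $q$ odd. For
$\lambda\in W^*$ put $B_\lambda=\lambda\circ B$. A {\it pair} is an element
$(\lambda,\mu)$ of $W^*\times W^*$, and its {\it rank} is
$$\rho(\lambda,\mu)=\rk\begin{pmatrix}B_\mu&B_\lambda\\B_\lambda&0\end{pmatrix}
=2\rk B_\lambda+\rk\bigl(B_\mu|_{\ker B_\lambda}\bigr).$$
This is at least $\rk B_\lambda$ and at least $\rk B_\mu$. We begin with a
version, for small fields, of a lemma of Flanders ([F]).

\paragraph*{Lemma 2.1} Suppose that all the members of a linear space of
maps $U\to U_1$ over $\Fq$ have rank at most $c$. Then they all map one
subspace of codimension at most $2c$ into one subspace of dimension at most
$2c$.

\paragraph*{Proof.} We may suppose that some member $\phi$ has rank $c>0$.
Let another member $\phi'$ induce a map
$\ker\phi\to U_1/\phi(U)$ of rank $c'$. In suitable bases, some minor of
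$T\phi+\phi'$ of size $c+c'$ is a polynomial of degree exactly $c$ in $T$.
It vanishes to order at least $c'$ at every element of $\Fq$. So
$c'\leq c/q\leq c/2$. Now apply induction to the space of induced maps.
\hfill$\Box$

\paragraph*{Proposition 2.2} Suppose that $\dim V,\dim W\leq D$, and that
$$\codim W'\leq\frac1\sigma\codim V'+\beta$$
for every subsystem, where $\sigma\geq1$. Let $s$ be a positive integer
with $q\geq2^{s^2}$. Then the number of pairs of rank $\rho$ is at most
$$(\rho+1)\,q^{\rho/\sigma+2\beta+10D/s}.$$

\paragraph*{Proof.} We first show that
\begin{equation}
\#\{\lambda:\rk B_\lambda=t\}\leq q^{t/\sigma+\beta+5D/s}.
\end{equation}
Let $\lambda$ be such a form and $U=\ker B_\lambda$. Put $W_0=0$, and choose
$x_1,\dots,x_s\in U$ in turn so that $W_i=W_{i-1}+B(x_i,U)$ has the largest
possible dimension. For some $i$ we have $\dim W_i/W_{i-1}\leq D/s$. Apply
(2.1) to the maps $B(x,\cdot):U\to W/W_{i-1}$, $x\in U$. We get a subsystem
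with $\codim V'\leq t+2D/s$ and $\codim W'\geq\codim W_{i-1}-2D/s$.
Therefore
$$\codim W_s\leq j:=t/\sigma+\beta+4D/s.$$

Let $Z\subset W^*\times V^s$ be the affine scheme of tuples
$(\lambda',x_1',\dots,x_s')$ with $B_{\lambda'}(x_i',\cdot)=0$ for all $i$.
A tangent vector $(\mu,y_1,\dots,y_s)$ at $(\lambda,x_1,\dots,x_s)$
satisfies $B_\mu(x_i,\cdot)+B_\lambda(y_i,\cdot)=0$. So $\mu$ vanishes on
$W_s$, and determines each $y_i$ modulo $U$. Hence the linear space
$\{\lambda\}\times U^s$ lies in a geometric component of $Z$ of dimension
at most $j+s(\dim V-t)$.

Now $Z$ is defined by at most $sD$ quadratic equations. By B\'ezout's
inequality ([Fu], 12.3.1), the degrees of its components add up to at most
$2^{sD}$. An affine variety of dimension $a$ and degree $b$ has at most
$bq^a$ points with coordinates in $\Fq$. Each $\lambda$ contributes
$q^{s(\dim V-t)}$ points, so there are at most $2^{sD}q^j$ such $\lambda$.
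This proves (5).

If $\rk B_\lambda=t$, the system $(\ker B_\lambda,W)$ satisfies the
hypothesis with $\beta+t/\sigma$ in place of $\beta$. By (5), at most
$q^{(t+t')/\sigma+\beta+5D/s}$ forms $\mu$ have rank $t'$ on
$\ker B_\lambda$. Multiply by (5) and sum over $2t+t'=\rho$. \hfill$\Box$

\medskip

Let $\mathbf V$ be an affine space under $V$, and let $Q:\mathbf V\to W$ be
a polynomial map of degree at most two with quadratic part $B$. Fix a
non-trivial additive character $\psi$ of $\Fq$. Following [HB1], put
$$\Sigma(\lambda,\mu)=\frac1{|V|}\sum_{x\in\mathbf V,\ \lambda\circ dQ_x=0}\psi(\mu Q(x)).$$

\paragraph*{Lemma 2.3} We have
$|\Sigma(\lambda,\mu)|\leq q^{-\rho(\lambda,\mu)/2}$. If
$\sum_{(\lambda,\mu)\neq0}|\Sigma(\lambda,\mu)|<1$, there is an
$x\in\mathbf V$ with $Q(x)=0$ and $dQ_x$ surjective.

\paragraph*{Proof.} The range of summation is empty or a coset of
$\ker B_\lambda$, so the first claim is the usual bound for a Gauss sum.
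The number of zeros $x$ with $\lambda\circ dQ_x=0$ is
$|V||W|^{-1}\sum_\mu\Sigma(\lambda,\mu)$, and $\Sigma(0,0)=1$. Under the
hypothesis, this number for $\lambda=0$ exceeds the sum of these numbers
over all $\lambda\neq0$. \hfill$\Box$

\medskip

The next statement is due, in a sharper form, to Heath-Brown ([HB1]).

\paragraph*{Corollary 2.4} Let $(V,W)$ be $\tau$-minimal, with
$\dim V,\dim W\leq D$. If $q$ exceeds a bound depending only on $r$ and
$D$, the system has a regular zero.

\paragraph*{Proof.} By minimality, non-zero pairs have positive rank. Let
$2\epsilon=\frac12-\frac1\tau>0$ and choose $s$ with $10D/s\leq\epsilon$.
For $q\geq2^{s^2}$, (2.2) bounds the sum in (2.3) by
$\sum_{\rho\geq1}(\rho+1)q^{-\epsilon\rho}$. This is less than $1$ for $q$
sufficiently big. \hfill$\Box$

\section*{3. Systems on Curves over Finite Fields}

Let $C$ be a smooth, projective, geometrically integral curve over $\Fq$,
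of large characteristic $p$, with function field $F$. Let
$B:\cale\times\cale\to\calw$ be a system of vector bundles of ranks $n,r$
on $C$ whose generic fibre is $\theta$-minimal over $F$. For a line bundle
$L$ of degree $N$ we obtain a system over $\Fq$,
$$V_L=H^0(C,\cale\otimes L),\qquad W_L=H^0(C,\calw\otimes L^2).$$
The terms $O(1)$ and the condition $N\gg0$ may depend on $C$, $\cale$,
$\calw$ and $B$, but not on $L$. By Riemann--Roch, $\dim V_L=nN+O(1)$ and
$\dim W_L=2rN+O(1)$ for $N\geq0$.

\paragraph*{Lemma 3.1} For $N\gg0$, the sum of $q^{-\rho/2}$ over the pairs
of $(V_L,W_L)$ of rank $\rho\geq N/(30n)$ is at most $q^{-N/(200n^2)}$.

\paragraph*{Proof.} Let $(V',W')$ be a subsystem. We use orders of
vanishing at the generic point, as in [SV]. Let $t\in F$ be a separating
element. The curve $C\otimes_{\Fq}F$ has a diagonal $F$-point, with local
parameter $\varpi=t\otimes1-1\otimes t$. Trivialize $L$ at the generic
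point of $C$. Let $V_a'\subset\cale_F$ be the space of values at the
diagonal of $\varpi^{-a}x$, where $x\in V'\otimes F$ vanishes there to
order at least $a$. Define $W_b'\subset\calw_F$ in the same way. Then
$\sum\dim V_a'=\dim V'$ and $\sum\dim W_b'=\dim W'$, and $V_a'=0$ for
$a>N+O(1)$. Hence
$$\sum_{a\leq N}\codim V_a'\leq\codim V'+O(1),\qquad
\codim W'\leq\sum_{b\leq2N}\codim W_b'+O(1).$$
Since $B(V_a',V_a')\subset W_{2a}'$, we have
$\theta\codim W_{2a}'\leq\codim V_a'$. The derivation $1\otimes d/dt$
preserves $W'\otimes F$ and sends $\varpi$ to $-1$. So
$W_{2a}'\subset W_{2a-1}'$ unless $p$ divides $a$. It follows that
$$\codim W'\leq\frac2\theta\codim V'+\frac{rN}p+O(1).$$

Apply (2.2) with $\sigma=\theta/2$ and $s=3000n^3$. As $p$ is large, we may
assume that $q\geq2^{s^2}$ and $2r/p\leq1/(300n^2)$. We have
$\frac12-\frac2\theta=\frac1{2n}$, and all ranks are $O(N)$. So the sum is
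at most $O(N^2)\,q^{-cN+O(1)}$, where
$$c=\frac1{60n^2}-\frac1{300n^2}-\frac1{300n^2}=\frac1{100n^2}.\eqno\Box$$

We say that a pair of $(V_L,W_L)$ is {\it carried} by an effective divisor
$G$ if both of its members vanish on $H^0(\calw\otimes L^2(-G))$.

\paragraph*{Lemma 3.2} For $N\gg0$, every pair of rank less than $N/(30n)$
is carried by a divisor of degree at most $0.7N$.

\paragraph*{Proof.} Fix a divisor $A$ and sections $e_1,\dots,e_n$ of
$\cale(A)$ which form a basis of $\cale_F$. By minimality the $B(e_i,e_j)$
span $\calw_F$. So $r$ of them define a subsheaf
$\calo(-2A)^r\subset\calw$ which contains $\calw(-A')$, for some effective
divisor $A'$.

Let $(\lambda,\mu)$ be the pair. Call $f\in H^0(L(-A))$ admissible if every
$fe_i$ lies in $\ker B_\lambda\cap\ker B_\mu$. This imposes fewer than
$N/15$ linear conditions on $f$. If $f\neq0$ is admissible, then $\lambda$
and $\mu$ kill $ff'B(e_i,e_j)$ for all $f'\in H^0(L(-A))$. So the pair is
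carried by ${\rm div}(f)+A'$, which has degree $N+O(1)$.

Take effective divisors $G_1,G_2,G_3$ with disjoint supports, each of
degree $0.45N+O(1)$. There are non-zero admissible sections vanishing on
$G_1+G_2$ and on $G_1+G_3$ respectively. Let $H$ and $H'$ be the resulting
divisors which carry the pair. Then
$$\deg\sup(H,H')\leq1.55N+O(1),\qquad\deg\inf(H,H')\leq0.65N+O(1).$$
The first bound gives $H^1(\calw\otimes L^2(-\sup(H,H')))=0$. So a section
of $\calw\otimes L^2$ vanishing on $\inf(H,H')$ is the sum of one vanishing
on $H$ and one vanishing on $H'$. Thus $\inf(H,H')$ carries the pair.
\hfill$\Box$

\medskip

A {\it local pair} at a closed point $P$ is a pair of $\Fq$-linear forms on
$\calw_P$ which vanish on $\m_P^a\calw_P$ for some $a$. Its rank is
computed on the $\Fq$-space $\cale_P/\m_P^a\cale_P$. A {\it family}
consists of a local pair at each closed point, almost all of them zero. Its
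rank is the sum of the local ranks.

Fix a trivialization of each stalk of $L$. If $\deg G\leq0.7N$ and
$N\gg0$, the restriction maps $V_L\to\cale|_G$ and $W_L\to\calw|_G$ are
surjective. So the pairs carried by $G$ correspond to the families which
factor through $\calw|_G$, and the correspondence preserves ranks.

\paragraph*{Lemma 3.3} There is a finite set $S_1$ of closed points such
that $\sum q^{-\rho/2}<\frac12$, the sum being over the non-zero families
which vanish at all points of $S_1$.

\paragraph*{Proof.} Let $S_0$ be the finite set where
$\cale\otimes\cale\to\calw$ is not surjective. Let $P\notin S_0$, and let
$\lambda$ vanish on $\m_P^a\calw_P$ but not on $\m_P^{a-1}\calw_P$. There
are $x,y\in\cale_P$ with $\lambda(\m_P^{a-1}B(x,y))\neq0$. The pairing
$(c,c')\mapsto B_\lambda(cx,c'y)$ on $\calo_P/\m_P^a$ is then
non-degenerate, so $\rk B_\lambda\geq a\deg P$.

Hence a family of rank $\rho$ which vanishes on $S_0$ factors through
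$\calw|_G$ with $\deg G\leq\rho$. There are finitely many of these for each
$\rho$. For $\rho\gg0$ choose $L$ with $2\rho\leq N\leq3\rho$. Since $W_L$
surjects onto $\calw|_G$ whenever $\deg G\leq2\rho$, these families give
distinct pairs of rank $\rho$ of $(V_L,W_L)$. By (3.1) they contribute at
most $q^{-\rho/(100n^2)}$.

So the sum over all families vanishing on $S_0$ converges. After removing
finitely many terms, what remains is less than $\frac12$. Let $S_1$ consist
of $S_0$ and the supports of the families removed. \hfill$\Box$

\paragraph*{Proposition 3.4} Let $S\supset S_1$ be a finite set of closed
points. For $P\in S$ let $x_P$ be a regular zero over the completion $F_P$.
Let $\cale^0,\calw^0$ be vector bundles which agree with $\cale,\calw$
outside $S$ and satisfy
\begin{equation}
B(x_P,\hat\cale^0_P)=\hat\calw^0_P,\qquad
B(\cale^0_P,\cale^0_P)\subset\m_P\calw^0_P\qquad(P\in S).
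\end{equation}
Then for every line bundle $L$ of sufficiently high degree, trivialized at
$S$, there is a section $x$ of $\cale\otimes L$ over $C\setminus S$ such
that
\begin{enumerate}
\item $Q(x)=0$, and $x\in x_P+\hat\cale^0_P$ for all $P\in S$;
\item $B(x,\cdot):\cale^0\otimes L\to\calw^0\otimes L^2$ is surjective, and
its kernel $\calk^0$ has $H^1(C,\calk^0)=0$.
\end{enumerate}

Note that (6) holds for $\cale^0_P=\m_P^a\cale_P$ and
$\hat\calw^0_P=\m_P^aB(x_P,\hat\cale_P)$ with $a$ sufficiently big. So
$\cale^0$ can be taken as small as we like at $S$.

\paragraph*{Proof.} Put $V=H^0(\cale^0\otimes L)$ and
$W=H^0(\calw^0\otimes L^2)$. Since $H^1(\cale^0\otimes L)=0$, the sections
over $C\setminus S$ which lie in $x_P+\hat\cale^0_P$ for all $P\in S$ form
an affine space $\mathbf V$ under $V$. By (6), $Q$ maps $\mathbf V$ to $W$.
We check the hypothesis of (2.3), applying (3.1) and (3.2) to the system
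$(\cale^0,\calw^0)$.

The pairs of rank at least $N/(30n)$ contribute less than $\frac12$. Every
other pair is carried by a divisor $G$ of degree at most $0.7N$, and
corresponds to a family $(\lambda_P,\mu_P)_P$. As $V\to\cale^0|_G$ is
surjective, $\Sigma(\lambda,\mu)$ is the product of the analogous local
averages.

Let $P\in S$. If $\lambda_P\neq0$, the local average is zero, because
$B(x,\hat\cale^0_P)=\hat\calw^0_P$ for all $x\in x_P+\hat\cale^0_P$. Suppose
that $\lambda_P=0$ and $\mu_P\neq0$, and let $a\geq1$ be least with
$\mu_P(\m_P^a\calw_P^0)=0$. Translating $x$ by
$y\in\m_P^{a-1}\hat\cale^0_P$ multiplies $\psi(\mu_PQ(x))$ by
$\psi(2\mu_PB(x_P,y))$. This is a non-trivial character of $y$, so the
local average is again zero.

Thus only families vanishing on $S$ contribute. By (3.3) the non-zero ones
contribute less than $\frac12$. By (2.3) there is an $x\in\mathbf V$ with
$Q(x)=0$ and $B(x,V)=W$. Since $\calw^0\otimes L^2$ is generated by its
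sections and $H^1(\cale^0\otimes L)=0$, the second assertion follows.
\hfill$\Box$

\section*{4. A local-global principle}

We first construct zeros at the closed points of a surface.

\paragraph*{Proposition 4.1} Let $(R,\m)$ be an excellent regular local
ring of dimension two, with finite residue field of large characteristic.
Let $(E,W)$ be a system of free $R$-modules of ranks $n,r$ which is
$\theta$-minimal at every prime of height one. Suppose that there is a
$z\in\m\setminus\m^2$ with $\delta(E/zE,W/zW)\leq6d$. Then $(E,W)$ has a
subsystem whose completion has a regular zero.

\paragraph*{Proof.} For a subsystem $(E',W')$ put
$$\Phi=\tau\,\ell(W/W')-\ell(E/E').$$
Let $E'_a=\{x\in E:z^ax\in E'\}$ and $W'_b=\{w\in W:z^bw\in W'\}$, so that
$B(E'_a,E'_{a'})\subset W'_{a+a'}$. Put
$$\varepsilon_a=\ell(E/(E'_a+zE)),\qquad\omega_b=\ell(W/(W'_b+zW)).$$
These sequences are non-increasing. On a module of finite length, the
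kernel and cokernel of $z$ have equal length. Hence
$\varepsilon_a=\ell(E'_{a+1}/E'_a)$ and $\ell(E/E')=\sum\varepsilon_a$, and
similarly $\ell(W/W')=\sum\omega_b$.

Call $(E',W')$ efficient if $\Phi(E',W')\geq\Phi(E'_1,W'_2)$. In that case
$\varepsilon_0\leq\tau(\omega_0+\omega_1)\leq2\tau\omega_0$. On the other
hand, (3) over $R/z$ gives $\theta\omega_0\leq\varepsilon_0+3n$. Since
$\theta-2\tau=1/(4r)$, an efficient subsystem satisfies
\begin{equation}
\varepsilon_0,\ \omega_0\leq c:=60nr.
\end{equation}

{\it We claim that $\Phi$ is bounded above.} Suppose not. For each
$\nu\geq1$ choose a subsystem $(E^\nu,W^\nu)$ with $\Phi\geq\nu$ and least
total colength. It is efficient. We have $l_\nu=\ell(W/W^\nu)\to\infty$ and
$\ell(E/E^\nu)\leq\tau l_\nu$. Fix an integer $M$ with
\begin{equation}
\theta(1-c/M)>2(\tau+c/M),
\end{equation}
and put $s=s_\nu=\lfloor l_\nu/M\rfloor$. For $\nu\gg0$ and $a\geq3M$ we
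have $E^\nu_{as}=E$ and $W^\nu_{as}=W$.

The residue field is finite. So, passing to a subsequence, we may assume
that for all $a$ and $i$ the images of $E^\nu_{as}$ and $W^\nu_{as}$ modulo
$\m^i$ are eventually independent of $\nu$. They define submodules
$E_a^\infty\subset\hat E$ and $W_a^\infty\subset\hat W$. Let $\tilde E_a$
and $\tilde W_a$ be their saturations with respect to $z$. These form
increasing sequences, and
$B(\tilde E_a,\tilde E_{a'})\subset\tilde W_{a+a'}$. Put
$$\tilde\varepsilon_a=\ell(\hat E/(\tilde E_a+z\hat E)),\qquad
\tilde\omega_b=\ell(\hat W/(\tilde W_b+z\hat W)).$$
For $\nu\gg0$ we have
\begin{equation}
\tilde\varepsilon_a\leq\varepsilon^\nu_{as},\qquad
\omega^\nu_{(b+1)s}\leq\tilde\omega_b\leq\omega^\nu_{bs}.
\end{equation}
The upper bounds hold because, by (7), the lengths on the right can be
computed modulo a fixed power of $\m$. For the lower bound, choose $i$ with
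$z^i\tilde W_b\subset W_b^\infty$. By (7),
$\m^{(i+1)c}W\subset W^\nu+z^{i+1}W$. So for $\nu\gg0$ we get
$z^i\tilde W_b\subset\hat W^\nu_{bs}+z^{i+1}\hat W$. Hence
$\tilde W_b\subset\hat W^\nu_{bs+i}+z\hat W$, and $i\leq s$ for $\nu\gg0$.

We next show that
\begin{equation}
\theta\sum_b\tilde\omega_b\leq2\sum_a\tilde\varepsilon_a.
\end{equation}
The quotients $\hat E/\tilde E_a$ and $\hat W/\tilde W_b$ have no
$z$-torsion and have finite length modulo $z$. By the Auslander--Buchsbaum
formula, $\tilde E_a$ and $\tilde W_b$ are free of ranks $n$ and $r$. So
they are the images of square matrices $g_a$ and $h_b$. The numbers
$\tilde\varepsilon_a$ and $\tilde\omega_b$ are the valuations of $\det g_a$
and $\det h_b$ in $\hat R/z$. The inclusions among these modules, and the
compatibility with $B$, amount to finitely many polynomial equations over
$R$ in the entries of $g_a,h_b$ and in auxiliary unknowns.

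Over an excellent henselian local ring, a solution of polynomial equations
in the completion can be approximated to any order by solutions in the ring
([A], [Po]). We apply this to the henselization of $R$. Without changing
the $\tilde\varepsilon_a$ and $\tilde\omega_b$, we may thus assume that the
matrices are defined, and the relations hold, over a local ring $R'$ of an
\'etale $R$-algebra with the same residue field. Then
$$\tilde\varepsilon_a=\sum_{\mathfrak p}\ell(R'/(\mathfrak p,z))\,v_{\mathfrak p}(\det g_a),\qquad
\tilde\omega_b=\sum_{\mathfrak p}\ell(R'/(\mathfrak p,z))\,v_{\mathfrak p}(\det h_b),$$
where $\mathfrak p\neq(z)$ runs over the primes of $R'$ of height one. At
each $\mathfrak p$, (1.2) gives
$\theta\sum v_{\mathfrak p}(\det h_b)\leq2\sum v_{\mathfrak p}(\det g_a)$.
This proves (10).

By (7), (9), (10) and monotonicity,
$$\theta(l_\nu-sc)\leq\theta s\sum_{b\geq1}\omega^\nu_{bs}
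\leq2s\sum_{a\geq0}\varepsilon^\nu_{as}\leq2(\tau l_\nu+sc).$$
As $s\leq l_\nu/M$, this contradicts (8). The claim is proved.

Since $\tau$ is rational, some subsystem $(E',W')$ maximizes $\Phi$. It is
efficient, and it is itself a $\tau$-minimal system. The map
$E'/zE'\to E/zE$ has a kernel of length $\varepsilon_0$, and its image is
free of rank $n$ over $R/z$. So $\dim E'/\m E'\leq n+c$, and likewise
$\dim W'/\m W'\leq r+c$. These bounds depend only on $r$. By (2.4) the
reduction of $(E',W')$ has a regular zero, and we conclude by (1.1).
\hfill$\Box$

\medskip

Let $K$ be as in (a) or (b) of the Introduction, with $p$ large. Let $T$ be
the ring of integers of the local field in case (a), and the given local
domain in case (b). By a {\it model} of $K$ we mean a regular integral
scheme $\calx$ of dimension two, projective over $T$, with function field
$K$, whose reduced special fibre $Y$ is a union of regular curves $C_i$
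with normal crossings. Models exist by [Li]. By blowing up closed points,
we can make any given fractional ideal invertible, and give normal
crossings to any given divisor.

\paragraph*{Theorem 4.2} Let $(\cale,\calw)$ be a system of vector bundles
of ranks $n,r$ on a model $\calx$, which is $\theta$-minimal at the generic
point of each $C_i$. Suppose that for every closed point $P$ the system
$(\cale_P,\calw_P)$ has a subsystem whose completion has a regular zero.
Then the system has a non-trivial zero over $K$.

\paragraph*{Proof.} The restriction of the system to each $C_i$ satisfies
the hypothesis of \S3, over the field of constants of $C_i$. Let $S$ be a
finite set of closed points which meets every $C_i$, and contains the
singular points of $Y$ and the set $S_1$ of each $C_i$. Let
$(\cale',\calw')$ be the system of coherent subsheaves which equals
$(\cale,\calw)$ outside $S$ and equals the given subsystem at each
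$P\in S$. Let $x_P\in\hat\cale'_P$ be the given regular zero.

Put $\cali=\calo(-Y)$, $\bar\cale=\cale'/\cali\cale'$ and
$\bar\calw=\calw'/\cali\calw'$. Choose $e$ with
$\cali^e\subset\m_T\calo_{\calx}$. Let $\calj\subset\calo_Y$ be the ideal
of $S$. By the Artin--Rees lemma there is an $M\geq1$ such that
$\calj^M\bar\cale$ and $\calj^M\bar\calw$ have no non-zero sections
supported on $S$. Then
$$\calj^M\bar\cale=\bigoplus_i\cale_i,$$
where $\cale_i$ is a vector bundle on $C_i$ equal to $\cale|_{C_i}$ outside
$S$. Indeed, at a node $uv=0$ the stalk is $u^M\bar\cale_P+v^M\bar\cale_P$,
and the intersection of the two terms is killed by $u$ and $v$.

Choose effective divisors $G_i$ on $C_i$, supported on $S$, such that
$\cali^a|_{C_i}(G_i)$ has a non-zero section for $0\leq a<e$. For
$P\in S\cap C_i$, the element $x_P$ gives a regular zero over the
completion at $P$ of the function field of $C_i$. Choose
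$\cale_i^0\subset\cale_i(-G_i)$ and $\calw_i^0$ satisfying (6). Finally let
$L$ be a sufficiently high power of an ample line bundle on $\calx$,
trivialized at $S$. Let $x_i$ and $\calk_i^0$ be given by (3.4) on $C_i$.

For $P\in S\cap C_i$, the difference $x_i-x_P$ on $C_i$ is an element
$y_{i,P}$ of the completed stalk of $\cale_i\subset\bar\cale$. The $x_i$ on
$Y\setminus S$ and the elements $x_P+\sum_iy_{i,P}$ at the points $P\in S$
glue to a section $\bar x$ of $\bar\cale\otimes L$. The section $Q(\bar x)$
lies in $\calj^M\bar\calw\otimes L^2$ and vanishes outside $S$. Hence
$Q(\bar x)=0$.

The map $B(\bar x,\cdot):\bar\cale\otimes L\to\bar\calw\otimes L^2$ is
surjective, by (3.4) outside $S$ and by Nakayama's lemma on $S$. Let
$\calk$ be its kernel. The sheaf $\calk_i^0(G_i)\subset\cale_i\otimes L$
lies in $\calk$, since its image lies in $\calj^M\bar\calw\otimes L^2$ and
is supported on $S$. By the choice of the $G_i$ we get, for $0\leq a<e$, a
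map $\bigoplus\calk_i^0\to\calk\otimes\cali^a$ whose cokernel has finite
support. Therefore $H^1(Y,\calk\otimes\cali^a)=0$, and
\begin{equation}
B(\bar x,\cdot):H^0(\bar\cale\otimes L\otimes\cali^a)\to H^0(\bar\calw\otimes L^2\otimes\cali^a)
\end{equation}
is surjective.

Consider the finitely generated $T$-modules
$$\mathbf E_a=H^0(\calx,\cali^a\cale'\otimes L),\qquad
\mathbf W_a=H^0(\calx,\cali^a\calw'\otimes L^2).$$
By Serre's vanishing theorem, $\mathbf E_a$ surjects onto the source of
(11) for $0\leq a<e$, and
$$\mathbf W_e\subset H^0(\calx,\m_T\calw'\otimes L^2)=\m_T\mathbf W_0.$$
Lift $\bar x$ to $x\in\mathbf E_0$. By (11), every such lift satisfies
$$B(x,\mathbf E_a)+\mathbf W_{a+1}=\mathbf W_a\qquad(0\leq a<e).$$
We have $Q(x)\in\mathbf W_1$. If $Q(x)\in\mathbf W_a$ with $1\leq a<e$,
choose $y\in\mathbf E_a$ with $Q(x)+2B(x,y)\in\mathbf W_{a+1}$. Then
$Q(x+y)\in\mathbf W_{a+1}$. After finitely many steps we have
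$Q(x)\in\m_T\mathbf W_0$ and
$B(x,\mathbf E_0)+\m_T\mathbf W_0=\mathbf W_0$.

By (1.1), the system $(\mathbf E_0,\mathbf W_0)$ has a regular zero. It is
non-zero, because $\mathbf W_0\neq0$. As $\cale'$ is torsion free, it gives
a non-trivial zero over $K$. \hfill$\Box$

\section*{5. The system $u$-invariants}

\paragraph*{Proposition 5.1} Let $K$ be as in (a) or (b), with $p$ large.
Then every semistable system of dimensions $n,r$ over $K$ has a non-trivial
zero.

\paragraph*{Proof.} Fix bases. Choose a model $\calx$ on which the
$\Delta_\alpha$ generate an invertible fractional ideal. We may also assume
that the support of its divisor, the poles of the coefficients $B_{ij}^l$
and $Y$ all lie in a union $D$ of regular curves with normal crossings.

At a point of codimension one outside $D$, take the lattices spanned by the
given bases. They have $\delta=0$, so they are $\theta$-minimal by (3). At
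each generic point of $D$, take lattices as in (1.5). These choices define
a system $(\cale,\calw)$ of reflexive sheaves. They are vector bundles,
since $\calx$ is regular of dimension two.

Let $P$ be a closed point. Choose regular parameters $u,v$ at $P$ such that
$uv$ vanishes on $D$. By (1), the invariants in bases of $\cale_P$ and
$\calw_P$ generate a principal ideal. By (1.5) it is $(u^av^b)$ with
$0\leq a,b\leq3d$. So (4.1) applies at $P$, with $z=u-v$. The proposition
now follows from (4.2). \hfill$\Box$

\paragraph*{Theorem 5.2} For every $r\geq1$ there is a number $p_0(r)$ such
that $u_r(K)=8r$ for every field $K$ as in (a) or (b) with $p>p_0(r)$.

\paragraph*{Proof.} A component of the special fibre of a model gives a
discrete valuation of $K$ whose residue field is a global function field of
odd characteristic. That field has an anisotropic form of dimension $4$, so
$K$ has one of dimension $8$. Taking $r$ copies of it in disjoint sets of
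variables gives $u_r(K)\geq8r$.

We prove the opposite inequality by induction on $r$, starting from
$u_0(K)=0$. Take $p_0(r)$ at least as big as the bounds for smaller $r$ and
the bound needed in (5.1). Suppose that a system $(V,W)$ over $K$, of
dimensions $n=8r+1$ and $r$, has only the trivial zero. Let $(V',W')$ be a
subsystem with $\codim W'=j\geq1$. It too has only the trivial zero, so
$\dim V'\leq8(r-j)$ by induction. Hence
$$\codim V'\geq8j+1\geq\frac nr\,j.$$
Thus the system is $(n/r)$-minimal, and it is semistable by (1.4). This
contradicts (5.1). \hfill$\Box$

\section*{References}

\begin{enumerate}

\item[{[A]}] Artin, M., \emph{Algebraic approximation of structures over
complete local rings, Publ. Math. I.H.\'E.S.} {\bf 36} (1969), 23--58.

\item[{[AK]}] Ax, J. and Kochen, S., \emph{Diophantine problems over local
fields I, Amer. J. Math.} {\bf 87} (1965), 605--630.

\item[{[BLM]}] Birch, B.J., Lewis, D.J. and Murphy, T.G.,
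\emph{Simultaneous quadratic forms, Amer. J. Math.} {\bf 84} (1962),
110--115.

\item[{[DW]}] Dietmann, R. and Wooley, T.D., \emph{Systems of cubic forms:
semistability, minimal models and local solubility}, arXiv:2612.43720.

\item[{[F]}] Flanders, H., \emph{On spaces of linear transformations with
bounded rank, J. London Math. Soc.} {\bf 37} (1962), 10--16.

\item[{[Fu]}] Fulton, W., \emph{Intersection Theory}, second edition,
Springer, 1998.

\item[{[HHK]}] Harbater, D., Hartmann, J. and Krashen, D.,
\emph{Applications of patching to quadratic forms and central simple
algebras, Invent. Math.} {\bf 178} (2009), 231--263.

\item[{[HB1]}] Heath-Brown, D.R., \emph{Zeros of systems of $p$-adic
quadratic forms, Compositio Math.} {\bf 146} (2010), 271--287.

\item[{[HB2]}] Heath-Brown, D.R., \emph{Artin's conjecture on zeros of
$p$-adic forms}, arXiv:1002.3754.

\item[{[K]}] Kempf, G.R., \emph{Instability in invariant theory, Ann. of
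Math.} {\bf 108} (1978), 299--316.

\item[{[La]}] Langton, S.G., \emph{Valuative criteria for families of
vector bundles on algebraic varieties, Ann. of Math.} {\bf 101} (1975),
88--110.

\item[{[L1]}] Leep, D.B., \emph{Systems of quadratic forms, J. reine angew.
Math.} {\bf 350} (1984), 109--116.

\item[{[L2]}] Leep, D.B., \emph{The $u$-invariant of $p$-adic function
fields, J. reine angew. Math.} {\bf 679} (2013), 65--73.

\item[{[Li]}] Lipman, J., \emph{Desingularization of two-dimensional
schemes, Ann. of Math.} {\bf 107} (1978), 151--207.

\item[{[PS]}] Parimala, R. and Suresh, V., \emph{The $u$-invariant of the
function fields of $p$-adic curves, Ann. of Math.} {\bf 172} (2010),
1391--1405; arXiv:0708.3128.

\item[{[Po]}] Popescu, D., \emph{General N\'eron desingularization and
approximation, Nagoya Math. J.} {\bf 104} (1986), 85--115.

\item[{[SV]}] St\"ohr, K.-O. and Voloch, J.F., \emph{Weierstrass points and
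curves over finite fields, Proc. London Math. Soc.} {\bf 52} (1986), 1--19.

\item[{[Z]}] Zahidi, K., \emph{On the $u$-invariant of $p$-adic function
fields, Comm. Algebra} {\bf 33} (2005), 2307--2314.

\end{enumerate}

\end{document}
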